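\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\title{Amenable groups with sofic profile above any computable bound,\\ and quantum channels that need as much memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

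\begin{document}
\maketitle

\begin{abstract}
How large can the sofic profile of an amenable group be? Douglas and Mghirbi reached $\exp(r^{1+o(1)})$, the limit of their counting method, and asked whether any sofic group goes further. We show that computability is the only ceiling. For every computable $f$ there is a finitely presented elementary amenable group with a finite piece whose models at accuracy $1/r$, by permutations or by unitaries, have size at least $f(r)$ for large $r$. The F\o lner function of the group also exceeds $f$, so the universal recursive bound that Gromov asked about does not exist.

The main new tool is a Higman-type theorem: every recursively presented locally finite group embeds in a finitely presented elementary amenable group. We apply a uniform version of it to a self-referential sequence of linear systems, supplied by the recent theorem $\mathrm{LIN\text{-}MIP}^*=\mathrm{RE}$.

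The groups also give quantum channels, each a limit of channels with finite maximally mixed baths, for which $n$ causal uses need $f(n)$ qubits of memory even with $\sqrt n$ bits of purity.
\end{abstract}

\section{Introduction}

An amenable group is sofic, so each of its finite pieces, or \emph{chunks}, has permutation models of every accuracy. Cornulier's \emph{sofic profile} $\sigma_E(r)$ is the size of the smallest model of the chunk $E$ with error at most $1/r$~\cite{Cor13}. Douglas and Mghirbi constructed a finitely presented elementary amenable group with a chunk of profile $\exp(r^{1+o(1)})$~\cite{DM}. Their lower bound comes from a counting criterion that stops at $\exp(O(r))$. They ask whether an amenable group can reach $\exp(cr)$, whether any sofic group can reach $\exp(r^{1+c})$, and what growth is possible for finitely presented amenable groups~\cite[Section~16, Problem~(2)]{DM}.

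Infinite profiles are now known: OpenAI found a non-sofic group (see~\cite[Section~1]{DM}), and Alekseev, Liu and Thom found non-hyperlinear groups~\cite{ALT}. The known finite profiles are still small. The announced soficity of Thompson's group $V$~\cite{CJM} makes the bound $\exp(cr/\log^2r)$ of~\cite[Section~8]{DM} a bound on a finite profile, and we know of no larger lower bound in any sofic group. There is one general ceiling, recalled in~\cite{DM}: a finite profile is a computable function of the integer $r$, because one can search for the smallest model. We show that finitely presented amenable groups obey no lower ceiling.

\begin{theoremA}
Let $f:\N\to\N$ be computable. There is a finite presentation of an elementary amenable group $\Gamma$, with a chunk $E$ and a word $z$ that is nontrivial in $\Gamma$, for which the following hold.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
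\item For all large integers $r$,
\[
f(r)\ \le\ \sigma_E(r)\ <\ \infty .
\]
\item Let $\Delta>0$, and let $r$ be large in terms of $\Delta$. Suppose that $\phi$ assigns unitaries in $U(D)$ to the generators, that every relator is mapped within $1/r$ of $I$ in the normalized Hilbert--Schmidt norm, and that $\|\phi(z)-I\|_2\ge\Delta$. Then $D\ge f(r)$.
\item The F\o lner function of $\Gamma$ is at least $f(r)$ for all large $r$.
\end{enumerate}
The generators, and all relators but one, do not depend on $f$.
\end{theoremA}

This answers the three questions above. It is optimal, since a function with no computable upper bound is not dominated by any finite profile. The group of~\cite{DM} keeps two advantages: it has a small explicit certificate, and its profile is known from both sides. Our presentations are produced by an algorithm and are large.

Part~(c) concerns an older question. Erschler showed that finitely generated amenable groups have arbitrarily large F\o lner functions~\cite{Erschler}, and Gromov asked whether one recursive function bounds those of all finitely presented amenable groups~\cite[p.~578]{Gromov}. Cavaleri proved that each such group, and each recursively enumerable class of them, has a recursive bound~\cite{Cavaleri}. By part~(c) there is no bound common to all. Kharlampovich, Myasnikov and Sapir proved statements of the same kind for Dehn functions and for the depth of residual finiteness~\cite{KMS}.

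\paragraph{Hard linear systems.} The large dimensions come from the theorem $\mathrm{LIN\text{-}MIP}^*=\mathrm{RE}$ with perfect completeness, proved in recent preprints by Fu, Yu, Zhang and Zhao~\cite{FYZZ} and by Xu~\cite{Xu}. We state it as Theorem~\ref{thm:lin} and do not reprove it. It gives finite systems of relations that are satisfiable in finite groups but have only enormous approximate solutions. Each of those finite groups has bounded profile. To obtain a single chunk of large profile, we must deduce infinitely many such systems from finitely many relations that hold in an amenable group. Higman's embedding theorem supplies finitely many relations, but its amalgams destroy amenability.

\paragraph{An embedding theorem.} Olshanskii and Osin ask whether every recursively presented amenable group embeds in a finitely presented amenable group~\cite[Problem~1.7]{OO}. We prove the locally finite case, without using Theorem~\ref{thm:lin}.

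\begin{theoremB}
Every recursively presented locally finite group embeds in a finitely presented elementary amenable group.
\end{theoremB}

Theorem~\ref{thm:uniform} is the uniform version needed for Theorem~A. Its proof starts from a locally finite algebra and reduces the number of relations in four steps.

\begin{center}
\begin{tabular}{lll}
\toprule
section & object & defining relations\\
\midrule
\ref{sec:recurrences} & an algebra $\A$ & finitely many recurrences on a lattice\\
\ref{sec:algebra} & an algebra $\B\supset\A$ & finitely many orbits of an abelian group $T$\\
\ref{sec:steinberg} & $G=\St(\B)\rtimes(H_3\times T)$ & finitely many, and those of a lamplighter\\
\ref{sec:boxes} & a group $\Gamma$ & finitely many\\
\bottomrule
\end{tabular}
\end{center}

Several ingredients are borrowed. Diophantine equations appear in proofs of Higman's theorem~\cite[Chapter~IV]{LS}, and Belyaev proved an analogue of that theorem for algebras~\cite{Belyaev}. Our presentation of the Steinberg group follows Krsti\'c and McCool~\cite{KM}, and indexing it by Houghton's group $H_3$ follows~\cite[Proposition~7.1]{DM}. The last step uses Baumslag's endomorphism of the lamplighter~\cite{Baumslag}. Grigorchuk and Bartholdi turn endomorphisms into finite presentations by ascending HNN extensions~\cite{Grigorchuk,Bartholdi}. Our endomorphisms are defined only on the lamplighter, so instead we spread their iterates over orthants, in a geometry like that of Bieri and Sach~\cite{BS}.

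\paragraph{Quantum memory.} Douglas and Mghirbi attach a quantum channel to a finite set of group relations and ask how much memory a device needs to serve $n$ uses of it, one after another. Their channel needs memory $n^{1+o(1)}$ at logarithmic purity, and $n^{1/2+o(1)}$ at the optimal exchange rate, called the rank rate. A maximally mixed bath imitating it to accuracy $1/r$ needs dimension $\exp(r^{1+o(1)})$. All three bounds can be raised. Section~\ref{sec:channel} recalls the definitions.

\begin{theoremC}
Let $f,g:\N\to\N$ be computable, with $g$ nondecreasing and unbounded. There is a channel $\Phi$ on a matrix algebra, in the closure of the channels with finite tracial factorizations, such that the following hold for all large $r$ and $n$. All services have error at most $1/16$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item A finite tracial factorization within diamond distance $1/r$ of $\Phi$ has bath dimension at least $f(r)$.
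\item If $\log n\le B\le n/r$, a service of $n$ uses with purity at most $B$ has memory at least $f(r)$. With purity at most $\sqrt n$ it has memory at least $f(n)$.
\item A service of $n$ uses at the rank rate has memory at least $n/g(n)$, whatever its purity.
\end{enumerate}
Nevertheless $\Phi$ has services of zero purity for every $n$, and services at the rank rate with memory $o(n)$.
\end{theoremC}

\paragraph{How to read this paper.} Section~\ref{sec:models} fixes conventions and states the theorem on linear systems. Part~I proves Theorem~B and is purely algebraic. Part~II proves Theorems~A and~C, and uses Part~I only through Theorem~\ref{thm:uniform}.

\section{Weighted models and linear systems}\label{sec:models}

We need lower bounds for permutations, for unitaries and for memory states. One notion of model covers all three. This section shows that such a model of a solution group is a good strategy for a game.

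\paragraph{Conventions.} We put $\N=\{0,1,\dots\}$ and $[x,y]=xyx^{-1}y^{-1}$, and logarithms have base two. A chunk is a finite subset $E\ni1$ of a group. Its profile $\sigma_E(r)$ is the least $D$ admitting a map $\pi:E\to\Sym(D)$ with $\pi(1)=\mathrm{id}$ such that
\[
d_H(\pi(x)\pi(y),\pi(xy))\le1/r\quad(x,y,xy\in E),\qquad d_H(\pi(x),\pi(y))\ge1-1/r\quad(x\ne y),
\]
where $d_H$ is the normalized Hamming distance. The F\o lner function at $r$ is the least size of a finite nonempty set $V$ with $|sV\setminus V|\le|V|/r$ for every generator $s$. Elementary amenable groups form the smallest class containing the finite and abelian groups and closed under subgroups, quotients, extensions and directed unions.

\paragraph{Weighted models.} Write $\|\cdot\|_F$ for the unnormalized Hilbert--Schmidt norm. A \emph{weighted model} of a finite presentation $\langle S\mid R\rangle$, of dimension $D$ and defect $\delta$, consists of a map $\phi:S\to U(D)$, extended to words, and a $D\times D$ matrix $\xi$ with $\|\xi\|_F=1$, such that
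\[
\|(\phi(w)-I)\xi\|_F\le\delta\quad(w\in R),\qquad\|\phi(s)\xi-\xi\phi(s)\|_F\le\delta\quad(s\in S).
\]
The \emph{displacement} of a word $w$ is $\|(\phi(w)-I)\xi\|_F$. These are the weighted norms of~\cite[Appendix~C]{DM}. For $\xi=I/\sqrt D$ the displacement is the normalized Hilbert--Schmidt distance $\|\phi(w)-I\|_2$.

Every word $w$ satisfies $\|\phi(w)\xi-\xi\phi(w)\|_F\le|w|\delta$. Displacement is subadditive and unchanged by inversion, and all matrices $U,V$ satisfy
\begin{equation}\label{eq:move}
\|VU\xi\|_F\le\|V\xi\|_F\,\|U\|+\|V\|\,\|U\xi-\xi U\|_F .
\end{equation}
Consequently, if $w$ is freely equal to $\prod_iu_iw_i^{\pm1}u_i^{-1}$ with $w_i\in R$, then
\begin{equation}\label{eq:derivation}
\|(\phi(w)-I)\xi\|_F\le\sum_i(2|u_i|+1)\,\delta .
\end{equation}

\paragraph{Linear systems.} A \emph{linear system} $L$ is a finite list of equations $x_1+x_2+x_3=b$ over $\F_2$, each in three distinct variables. In its game Alice receives a uniformly random equation and Bob a uniformly random variable of that equation. They win if Alice returns an assignment satisfying the equation and Bob returns the same value for his variable. The supremum of the winning probabilities of finite-dimensional entangled strategies is $\omega^*(L)$. We allow general measurements, which by Naimark's theorem does not change the supremum.

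The \emph{solution group} $\mathcal S(L)$ is generated by the variables and a letter $J$~\cite{CLS}. Its relators are the squares of the generators, the commutators $[J,x]$, the commutators of variables that share an equation, and the word $x_1x_2x_3J^{-b}$ for each equation.

\begin{theorem}[{Fu, Yu, Zhang and Zhao~\cite[Theorem~1]{FYZZ}}]\label{thm:lin}
From a Turing machine $M$ and an input $n$ one can compute a linear system $L_{M,n}$ with the following properties. If $M$ halts on $n$, then $\mathcal S(L_{M,n})$ has a nonzero finite-dimensional unitary representation with $J\mapsto-I$. Otherwise $\omega^*(L_{M,n})\le0.9135$.
\end{theorem}

The next lemma is a weighted form of the passage from approximate representations to strategies used by Slofstra and Vidick~\cite{SV}.

\begin{lemma}[Models give strategies]\label{lem:strategy}
There is an absolute rational constant $c_0>0$ with the following property. Suppose that $\mathcal S(L)$ has a weighted model of dimension $D$ and defect $\delta$ in which $J$ has displacement at least $\Delta>0$, and that $\delta\le c_0\Delta$. Then the game of $L$ has a strategy on $\mathbb C^D\otimes\mathbb C^D$ that wins with probability at least $0.99$.
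\end{lemma}

\begin{proof}
Put $\varepsilon=\delta/\Delta$, $Z=\phi(J)$ and $\psi=(I-Z)\xi/\|(I-Z)\xi\|_F$. All implied constants are absolute.

\emph{The state.} For every relator $w$ and the image $U$ of every generator,
\begin{equation}\label{eq:psi}
\|(Z+I)\psi\|_F=O(\varepsilon),\quad\|(\phi(w)-I)\psi\|_F=O(\varepsilon),\quad\|U\psi-\psi U\|_F=O(\varepsilon).
\end{equation}
The first bound holds because $J^2$ is a relator. The second holds because $(I-Z)\xi$ is within $\delta$ of $\xi(I-Z)$. The third follows from~\eqref{eq:move} and
\[
U(I-Z)\xi-(I-Z)\xi U=([Z,U]-I)UZ\xi+(I-Z)(U\xi-\xi U).
\]

\emph{The observables.} For a variable $x$ let $O_x=\operatorname{sgn}\operatorname{Re}\phi(x)$, with $\operatorname{sgn}0=1$. This is a self-adjoint unitary. On the unit circle $|t-\operatorname{sgn}\operatorname{Re}t|\le|t^2-1|$, so by~\eqref{eq:psi} both $(O_x-\phi(x))\psi$ and $\psi(O_x-\phi(x))$ have norm $O(\varepsilon)$. Hence $\|O_x\psi-\psi O_x\|_F=O(\varepsilon)$.

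Fix an equation $x_1+x_2+x_3=b$. Consider formal noncommutative polynomials in $Z^{\pm1}$, $\phi(x_i)^{\pm1}$ and $O_{x_i}$. Let $\mathcal I$ be the ideal generated by $Z+I$, the differences $O_{x_i}-\phi(x_i)$, and the $\phi(w)-I$ for the squares, the commutators and the equation itself. By~\eqref{eq:move}, with $\psi$ in place of $\xi$, every fixed $p\in\mathcal I$ has $\|p\psi\|_F=O(\varepsilon)$. Modulo $\mathcal I$ the $O_{x_i}$ are commuting involutions with product $(-1)^b$.

\emph{The strategy.} Regard $\psi$ as a vector of $\mathbb C^D\otimes\mathbb C^D$. Alice acts by left multiplication and Bob by right multiplication. Put $P_x^a=(I+(-1)^aO_x)/2$. Alice measures her three observables in turn, and Bob measures his. They answer $(a_1,a_2,a_3)$ and $a$ with probability $\|P\psi P_{x_i}^a\|_F^2$, where $P=P_{x_3}^{a_3}P_{x_2}^{a_2}P_{x_1}^{a_1}$. If these answers lose, then $PP_{x_i}^a\in\mathcal I$, so
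\[
\|P\psi P_{x_i}^a\|_F\le\|PP_{x_i}^a\psi\|_F+O(\varepsilon)=O(\varepsilon).
\]
Up to the names of the variables only finitely many polynomials occur. The losing probability is therefore $O(\varepsilon^2)$ with an absolute constant.
\end{proof}

\part{The embedding (Theorem B)}

\section{Recurrences}\label{sec:recurrences}

The first step replaces an arbitrary enumerable list of relations by finitely many recurrences on a lattice.

From now on an \emph{algebra} is an associative unital $\F_2$-algebra. It is \emph{locally finite} if its finitely generated subalgebras are finite. A group or algebra is \emph{recursively presented} if it has a presentation with countably many generators and a recursively enumerable set of relations. Fix a standard enumeration $(\mathcal W_e)_{e\in\N}$ of the recursively enumerable subsets of $\Z^4$, and put
\[
\A_e=\bigl\langle X_i\ (i\in\Z)\bigm|X_0=0,\ X_1=1,\ X_iX_j+X_k=X_l\ \text{ for }(i,j,k,l)\in\mathcal W_e\bigr\rangle .
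\]
Every recursively presented algebra is some $\A_e$, and $e$ and the names $X_i$ of the given generators can be computed from the presentation. To see this, list the elements of the free algebra effectively and without repetition as $(p_i)_{i\in\Z}$, with $p_0=0$ and $p_1=1$. Take the quadruples with $p_ip_j+p_k=p_l$, together with the quadruples $(0,0,k,0)$ for which $p_k=0$ is a defining relation.

Let $\Lambda=\Z^d$. A \emph{family} $g$ is a collection of generators $g(n)$, $n\in\Lambda$. Write $k=(k',k'')$ for a point of $\Lambda^2$, and put $(g\otimes h)(k)=g(k')h(k'')$. A \emph{recurrence} is a set of relations
\begin{equation}\label{eq:recurrence}
\sum_t(g_t\otimes h_t)(\lambda_tn+m_t)=0\qquad(n\in\Lambda),
\end{equation}
where the sum is finite, the maps $\lambda_t:\Lambda\to\Lambda^2$ are linear, and $m_t\in\Lambda^2$.

\begin{proposition}[Finitely many recurrences]\label{prop:recurrences}
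There are $d$ and a finite set of families, including $\one$ and $X$, such that every $\A_e$ is presented by these families, the relations $\one(n)=1$, and finitely many recurrences, with $X_i=X(i,0,\dots,0)$. The presentation depends on $e$ only through one vector $m_t$ in one recurrence, and that vector is computable from $e$.
\end{proposition}

\begin{proof}
The set of $(e,i,j,k,l)$ with $(i,j,k,l)\in\mathcal W_e$ is recursively enumerable, hence Diophantine over $\Z$ by the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Mat}. After naming intermediate products, it is the projection to the first five coordinates of the set of $n\in\Z^d$ that solve a finite system $\alpha_t(n)\alpha'_t(n)=\alpha''_t(n)$ of equations between integer affine forms.

Take generators $\chi(a)$, $\mu(a,b,c)$, $X(a)$ and $\zeta(n)$, for $a,b,c\in\Z$ and $n\in\Z^d$, with the relations
\begin{gather*}
\chi(0)=1,\qquad\chi(-1)=0,\qquad\chi(a)\chi(a+1)=\chi(a),\\
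\mu(a,0,c)=\chi(c)\chi(-c),\qquad\mu(a,b+1,c+a)=\mu(a,b,c),\\
\zeta(n)=\prod_t\mu\bigl(\alpha_t(n),\alpha'_t(n),\alpha''_t(n)\bigr)\cdot\bigl(X(n_2)X(n_3)+X(n_4)+X(n_5)\bigr),\\
X(0)=0,\qquad X(1)=1,\qquad\zeta(e,n_2,\dots,n_d)=0 .
\end{gather*}
By induction in both directions, the first line says exactly that $\chi(a)$ is $1$ for $a\ge0$ and $0$ otherwise. The second then says that $\mu(a,b,c)$ is $1$ if $c=ab$ and $0$ otherwise. The third defines $\zeta$, and the fourth becomes the list of relations of $\A_e$.

To reach the form~\eqref{eq:recurrence}, index every family by $\Lambda$ and add recurrences saying that it ignores its unused coordinates. Introduce a family for each partial product in the third line. Finally, pad terms of degree less than two with the family $\one$. The number $e$ occurs only in the last relation displayed.
\end{proof}

\section{An algebra with finitely many orbits of relations}\label{sec:algebra}

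Translations of the lattice do not preserve the recurrences, so they do not act on $\A_e$. We enlarge the algebra so that the index $n$ becomes the label of a basis vector. A whole recurrence is then one identity between operators, and translations act on the operators by conjugation. The operators are arranged in a cycle of length five, which keeps the larger algebra locally finite.

\begin{proposition}[Finitely many orbits]\label{prop:algebra}
For each $e$ there are an algebra $\B=\F_2\langle\Omega\rangle/(\mathcal P)$ and a free abelian group $T$ of finite rank, permuting $\Omega$ and $\mathcal P$ with finitely many orbits, such that:
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item there is an injective ring homomorphism $\iota:\A_e\to\B$, not required to preserve $1$, and $\iota(X_i)$ is a monomial computable from $i$;
\item if $\A_e$ is locally finite, so is $\B$.
\end{enumerate}
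Of the data $\Omega,T,\mathcal P$, only one orbit in $\mathcal P$ depends on $e$, and it does so computably.
\end{proposition}

\begin{proof}
Write $\A=\A_e$, presented as in Proposition~\ref{prop:recurrences}. Let $g,h$ run over the families. Let $\lambda$ run over the linear maps that occur in the recurrences, together with $0$, $\pi'(n)=(n,0)$ and $\pi''(n)=(0,n)$.

\emph{The operators.} Consider the right $\A$-module $M=M_0\oplus\dots\oplus M_4$. Here $M_0=\A$, the modules $M_1$ and $M_4$ are free on vectors $|k\rangle$ with $k\in\Lambda$, and $M_2$ and $M_3$ are free on vectors $|k\rangle$ with $k\in\Lambda^2$. Let $T=\Lambda\times\Lambda^2\times\Lambda^2\times\Lambda$. An element $s=(s_1,\dots,s_4)$ of $T$ fixes $M_0$ and translates the basis of $M_i$ by $s_i$.

The set $\Omega$ consists of letters $\mathsf e_0,\dots,\mathsf e_4$, which act as the five projections, and the following letters, called \emph{arrows}. In the table $n\in\Lambda$ and $m\in\Lambda^2$, and each arrow is zero on the other summands.
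\begin{center}
\begin{tabular}{llll}
\toprule
arrow & direction & action & index after applying $s$\\
\midrule
$\mathsf v[n]$ & $M_0\to M_1$ & $1\mapsto|n\rangle$ & $n+s_1$\\
$\mathsf a_\lambda[m]$ & $M_1\to M_2$ & $|k\rangle\mapsto|\lambda k+m\rangle$ & $m+s_2-\lambda s_1$\\
$\mathsf b[m]$ & $M_2\to M_3$ & $|k\rangle\mapsto|k+m\rangle$ & $m+s_3-s_2$\\
$\mathsf c_h[m]$ & $M_3\to M_4$ & $|k\rangle\mapsto|k'+m'\rangle\,h(k''+m'')$ & $m+\pi's_4-s_3$\\
$\mathsf d_g[n]$ & $M_4\to M_0$ & $|k\rangle\mapsto g(k+n)$ & $n-s_4$\\
\bottomrule
\end{tabular}
\end{center}
The last column defines an action of $T$ on $\Omega$, fixing the $\mathsf e_i$, with finitely many orbits. On the operators it is conjugation by $s$. We define $\mathcal P$ as the union of the orbits of finitely many relations, each of which holds on $M$. All of $\mathcal P$ then holds on $M$, so $\B$ acts on $M$.

The first relations say that the $\mathsf e_i$ are orthogonal idempotents with sum $1$, and that $\mathsf x=\mathsf e_j\mathsf x\mathsf e_i$ for an arrow $\mathsf x$ from $M_i$ to $M_j$.

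\emph{Sliding indices.} As operators, the products
\[
\mathsf a_\lambda[m]\mathsf v[n],\qquad\mathsf b[l]\mathsf a_\lambda[m],\qquad\mathsf c_h[l]\mathsf b[m],\qquad\mathsf d_g[n]\mathsf c_h[m]
\]
depend on their pairs of indices only through $\lambda n+m$, $l+m$, $l+m$ and $m+\pi'n$, respectively. We impose this in $\B$, and finitely many orbits suffice. Indeed, in each case the requirement is invariance under translation by a finitely generated subgroup of the lattice of pairs. The group $T$ acts on that lattice transitively by translations: in the four cases $s_1,s_2,s_3,s_4$ moves one index arbitrarily, and $s_2,s_3,s_2,s_3$ then moves the other index alone. So one orbit for each generator of the subgroup is enough. We also impose the orbits of $\mathsf a_\lambda[0]\mathsf v[0]=\mathsf a_0[0]\mathsf v[0]$, which contain $\mathsf a_\lambda[m]\mathsf v[0]=\mathsf a_0[m]\mathsf v[0]$ for all $m$.

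Abbreviate
\[
\mathsf w_{h,\lambda}[m]=\mathsf c_h[m]\mathsf b[0]\mathsf a_\lambda[0],\qquad\mathsf u_h(k)=\mathsf w_{h,0}[k]\mathsf v[0],\qquad\mathsf p_{g,h}(k)=\mathsf d_g[0]\mathsf u_h(k).
\]
The sliding relations give, in $\B$,
\begin{equation}\label{eq:slide}
\begin{gathered}
\mathsf c_h[m_3]\mathsf b[m_2]\mathsf a_\lambda[m_1]\mathsf v[n]=\mathsf u_h(\lambda n+m_1+m_2+m_3),\\
\mathsf d_g[n]\mathsf u_h(k)=\mathsf p_{g,h}(k+\pi'n).
\end{gathered}
\end{equation}
Thus every path of five arrows from $M_0$ to $M_0$ equals some $\mathsf p_{g,h}(k)$. This element acts on $M_0$ as left multiplication by $g(k')h(k'')$.

\emph{The remaining relations.} Impose the orbits of
\begin{gather}
\mathsf w_{h,\pi''}[0]=\mathsf u_\one(0)\,\mathsf d_\one[0]\,\mathsf w_{h,\pi''}[0],\label{eq:factor}\\
\mathsf d_g[0]\mathsf w_{\one,\pi'}[0]=\mathsf d_\one[0]\mathsf w_{g,\pi''}[0],\label{eq:same}\\
\mathsf d_\one[0]\mathsf w_{\one,\pi'}[0]=\mathsf d_\one[0]\mathsf w_{\one,0}[0],\qquad\mathsf p_{\one,\one}(0)=\mathsf e_0,\label{eq:unit}
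\end{gather}
and, for each recurrence~\eqref{eq:recurrence}, the orbit of
\begin{equation}\label{eq:operator-recurrence}
\sum_t\mathsf d_{g_t}[0]\mathsf w_{h_t,\lambda_t}[m_t]=0 .
\end{equation}
These hold on $M$. On $|n\rangle\in M_1$, both sides of~\eqref{eq:factor} give $|0\rangle h(n)$, both sides of~\eqref{eq:same} give $g(n)$, and both sides of the first relation in~\eqref{eq:unit} give $1$. The left side of~\eqref{eq:operator-recurrence} gives the left side of~\eqref{eq:recurrence}. This completes the definition of $\B$.

\emph{The embedding.} Multiply~\eqref{eq:same} on the right by $\mathsf v[n]$ and use~\eqref{eq:slide}. This gives $\mathsf p_{g,\one}(n,0)=\mathsf p_{\one,g}(0,n)$; call this element $\hat g(n)$. In the same way~\eqref{eq:unit} gives $\hat\one(n)=\mathsf e_0$. Next apply $s=(0,0,0,k')$ to~\eqref{eq:factor} and multiply on the right by $\mathsf v[k'']$:
\[
\mathsf u_h(k)=\mathsf u_\one(k',0)\,\mathsf d_\one[-k']\,\mathsf u_h(k)=\mathsf u_\one(k',0)\,\hat h(k'').
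\]
Multiplying on the left by $\mathsf d_g[0]$ yields
\begin{equation}\label{eq:product}
\mathsf p_{g,h}(k)=\hat g(k')\,\hat h(k'').
\end{equation}
Finally,~\eqref{eq:operator-recurrence} multiplied by $\mathsf v[n]$ says that the elements $\hat g(n)$ satisfy the recurrences. So $g(n)\mapsto\hat g(n)$ defines a homomorphism $\iota:\A\to\mathsf e_0\B\mathsf e_0$ with $\iota(1)=\mathsf e_0$. It is injective, because $\iota(a)$ acts on $M_0=\A$ as left multiplication by $a$.

\emph{Local finiteness.} A finite subset of $\B$ lies in the subalgebra generated by the $\mathsf e_i$ and finitely many arrows. This subalgebra is spanned by the paths in those arrows, the $\mathsf e_i$ being the paths of length zero. Only finitely many of the paths go from $M_0$ to $M_0$ in five steps. By~\eqref{eq:slide} and~\eqref{eq:product} they lie in $\iota(\A)$, so if $\A$ is locally finite they generate, with $\mathsf e_0$, a finite ring $C$. Every path has length at most four, or has the form $pcp'$ with $c\in C$ and $p,p'$ paths of length at most four. The subalgebra is therefore finite.
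\end{proof}

\section{Steinberg groups}\label{sec:steinberg}

We pass from the algebra to a group of elementary matrices. Symmetry reduces its relations to a finite set, except for one family of commutation relations. That family consists of the relations of a lamplighter group.

\paragraph{Houghton's group.} Let $Y=\{1,2,3\}\times\N$, a union of three rays, and let $H=H_3$ be the group of permutations of $Y$ that translate each ray along itself outside a finite set. It is an extension of the finitary symmetric group by $\Z^2$, hence elementary amenable, and it is finitely presented~\cite{Brown}. It is transitive on $k$-tuples of distinct points for every $k$. The pointwise stabilizer of a finite set is isomorphic to $H$, by renumbering the remaining points of each ray. We write $1,2,3,4$ for four fixed points of $Y$.

The next lemma is standard; compare~\cite{Cor06} and~\cite[Proposition~7.1]{DM}.

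\begin{lemma}[Presentations by orbits]\label{lem:orbits}
Let a finitely presented group $P$ act on a set $\mathcal X$ with finitely many orbits and finitely generated stabilizers, and let $\mathcal R$ be a $P$-invariant set of words in $\mathcal X^{\pm1}$. Then $\langle\mathcal X\mid\mathcal R\rangle\rtimes P$ is obtained from a finite presentation, independent of $\mathcal R$, by adding one relator for each orbit in $\mathcal R$.
\end{lemma}

\begin{proof}
To a presentation of $P$ adjoin one letter $x$ from each orbit, and make it commute with generators of its stabilizer. Then $pxp^{-1}$ depends only on the point $p\cdot x$, so the group is the semidirect product of the free group $F(\mathcal X)$ with $P$. In it, the words in one orbit of $\mathcal R$ are conjugate.
\end{proof}

\paragraph{The Steinberg group.} For an algebra $\B$, the group $\St(\B)$ has generators $x_{ij}(a)$, for distinct $i,j\in Y$ and $a\in\B$, and relations
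\begin{gather*}
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\ne k),\\
[x_{ij}(a),x_{kl}(b)]=1\quad(j\ne k,\ i\ne l).
\end{gather*}
It maps onto the group $E(\B)$ generated by the elementary matrices. We use two classical facts~\cite[Theorems~5.1, 5.3 and~5.10]{Milnor}: the kernel $K_2(\B)$ of this map is central, and every central extension of $\St(\B)$ splits.

The following presentation is a variant of that in~\cite{KM}. We include the proof because it matters that only~(S2) involves two arbitrary letters.

\begin{lemma}[A short presentation]\label{lem:steinberg}
The group $\St(\F_2\langle\Omega\rangle)$ is presented by the generators $x_{ij}(a)$, $a\in\Omega\cup\{1\}$, and the following relations, in which $a,b\in\Omega\cup\{1\}$.
\begin{enumerate}[label=\textup{(S\arabic*)},itemsep=1pt]
\item $x_{ij}(a)^2=1$.
\item $[x_{ij}(a),x_{kl}(b)]=1$ if $j\ne k$ and $i\ne l$.
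\item $[x_{ij}(a),x_{jk}(1)]=x_{ik}(a)=[x_{ij}(1),x_{jk}(a)]$ for distinct $i,j,k$.
\end{enumerate}
Killing $x_{ij}(p)$ for all $i\ne j$ and $p\in\mathcal P$ gives $\St(\F_2\langle\Omega\rangle/(\mathcal P))$.
\end{lemma}

\begin{proof}
\emph{An identity.} In any group, if $x$ commutes with $z$, and $[y,z]$ commutes with $z$ and with $[x,y]$, then
\begin{equation}\label{eq:assoc}
[x,[y,z]]=[[x,y],z].
\end{equation}
Indeed, with $p=[x,y]$ and $q=[y,z]$ we have $xqx^{-1}=[py,z]=pqp^{-1}[p,z]=[p,z]\,q$.

\emph{Monomials.} Work in the group presented by (S1)--(S3). Suppose that $x_{ij}(w)$ has been defined for monomials of length at most $n$, that (S1) and (S2) hold for all such monomials, and that $[x_{ij}(u),x_{jk}(v)]=x_{ik}(uv)$ whenever $|uv|\le n$. This is the case for $n=1$.

Let $w=umv$ have length $n+1$, with $u,v$ nonempty and $m$ possibly empty. For distinct $i,j,j',k$, apply~\eqref{eq:assoc} to $x_{ij}(u)$, $x_{jj'}(m)$ and $x_{j'k}(v)$:
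\[
[x_{ij}(u),x_{jk}(mv)]=[x_{ij'}(um),x_{j'k}(v)].
\]
So, for a factorization $w=uv$ into nonempty monomials, $[x_{ij}(u),x_{jk}(v)]$ depends neither on the factorization nor on $j$. (Two choices with the same $j$ are compared through a third.) Call this element $x_{ik}(w)$.

Let $p\ne k$ and $q\ne i$, and choose $j\notin\{i,k,p,q\}$. If $|w'|\le n$, then $x_{pq}(w')$ commutes with $x_{ij}(u)$ and $x_{jk}(v)$, hence with $x_{ik}(w)$. With this known, the same argument applies when $|w'|=n+1$. So (S2) holds. In particular $x_{ik}(w)$ commutes with $x_{ij}(u)$, which gives $x_{ik}(w)^2=[x_{ij}(u)^2,x_{jk}(v)]=1$. Finally apply~\eqref{eq:assoc} as above to the triples of monomials $(u,v,1)$ and $(1,u,v)$. This gives (S3) for $w$ and completes the induction.

\emph{Polynomials.} Define $x_{ij}$ on a sum of monomials as the product of its values. The commutator $[x_{ij}(\cdot),x_{jk}(\cdot)]$ is additive in each argument, because the elements $x_{ik}(w)$ commute with both. So all Steinberg relations hold, and the natural map to $\St(\F_2\langle\Omega\rangle)$ has an inverse. In any quotient of this group, the polynomials $p$ with $x_{ij}(p)=1$ for all $i\ne j$ form a two-sided ideal. This proves the last statement.
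\end{proof}

\paragraph{One lamplighter.} Let $W=(\Z/2)^m\wr\Z^q$. Let $S_0=\{y_1,\dots,y_m,t_1,\dots,t_q\}$ be its standard generating set, consisting of a basis of the lamp at the origin and a basis of $\Z^q$. Let $N$ be the kernel of $F(S_0)\to W$.

\begin{proposition}\label{prop:relative}
Let $\B$ and $T$ be as in Proposition~\ref{prop:algebra}, and let $G=\St(\B)\rtimes(H\times T)$, where $H$ permutes indices and $T$ acts on $\B$. For suitable $m$ and $q$,
\[
G=\langle S\mid R\cup N\rangle,\qquad S\supset S_0,\qquad S\text{ and }R\text{ finite}.
\]
Only one word of $R$ depends on $e$, and it does so computably. If $\A_e$ is locally finite, then $G$ is elementary amenable.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:orbits} to the presentation of Lemma~\ref{lem:steinberg}. The generators form finitely many orbits under $H\times T$. Each stabilizer is the product of a copy of $H$ with a subgroup of $T$, so it is finitely generated. The relations (S1) and (S3) form finitely many orbits. For the relations $x_{ij}(p)=1$ it suffices to take the orbit of one word for $x_{12}(p)$, for one $p$ in each orbit of $\mathcal P$.

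In (S2) the sets $\{i,k\}$ and $\{j,l\}$ are disjoint. So, up to the action of $H$, these relations say that the generators $x_{ij}(a)$ with $i\in\{1,2\}$ and $j\in\{3,4\}$ commute with one another. Those generators are the $T$-conjugates of finitely many of them, which we name $y_1,\dots,y_m$. Let $t_1,\dots,t_q$ be a basis of $T$. Then the words of $N$ are trivial in $G$, and they imply (S2).

If $\A_e$ is locally finite, then so are $\B$ and $E(\B)$. Since $\St(\B)$ is a central extension of $E(\B)$, the group $G$ is elementary amenable.
\end{proof}

\section{Boxes}\label{sec:boxes}

It remains to replace $N$ by finitely many relations. The set $N$ is generated from a finite set by $q$ endomorphisms, and we realize these endomorphisms as translations in $Y^q$. A copy of $G$ sits at every point of $Y^q$ and a copy of $W$ on every infinite box. Removing a face from a box applies one endomorphism.

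Let $\beta_i$ be the endomorphism of $F(S_0)$ that fixes every $t_j$ and sends $y_k$ to $y_k\,t_iy_kt_i^{-1}$. On $W$ it induces multiplication of the lamps by $1+t_i$, and these induced endomorphisms commute. Put $t^v=t_1^{v_1}\cdots t_q^{v_q}$, and let $R_0\subset N$ consist of the words
\[
[t_i,t_j],\qquad y_k^2,\qquad[y_k,t^vy_lt^{-v}]\quad(v\in\{0,1\}^q).
\]

\begin{lemma}[Baumslag's argument~\cite{Baumslag}]\label{lem:baumslag}
If a normal subgroup $N'$ of $F(S_0)$ contains $R_0$ and satisfies $\beta_i(N')\subset N'$ for all $i$, then it contains $N$.
\end{lemma}

\begin{proof}
Work modulo $N'$ and put $y_k(v)=t^vy_kt^{-v}$. Let $V$ be the set of $v\in\Z^q$ such that $y_k(u)$ and $y_l(u+v)$ commute for all $k,l,u$. We must show that $V=\Z^q$. Let $v\in V$, and let $e_i$ be the $i$th basis vector. Applying $\beta_i$ shows that $y_k(0)y_k(e_i)$ commutes with $y_l(v)y_l(v+e_i)$. The four pairs formed by one factor from each product have differences $v$, $v$, $v-e_i$ and $v+e_i$. If three of the pairs commute, so does the fourth. Hence $v-e_i\in V$ if and only if $v+e_i\in V$. So $V$ contains every axis-parallel line of which it contains two adjacent points. Starting from $\{0,1\}^q$ and treating the coordinates in turn gives $V=\Z^q$.
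\end{proof}

\paragraph{Cells and boxes.} A \emph{tail} is an injective sequence $\theta:\N\to Y$ such that, for some $k\in\Z$, $\theta(n)=(1,n+k)$ for all large $n$. Its \emph{head} is the point $\theta(0)$, and its \emph{rest} is the tail $n\mapsto\theta(n+1)$. Every point is the head of some tail, and every tail is the rest of some tail.

The group $H$ acts on tails by composition. The action is transitive, since the complement of a tail differs from the union of rays $2$ and $3$ by a finite set and can be renumbered as two rays. The stabilizer of the tail $n\mapsto(1,n)$ is the Houghton group of the other two rays. It is generated by a shift and a transposition, and it is transitive on the points of those rays.

A \emph{cell} is a point of $Y$ or a tail. A \emph{box} is a $q$-tuple $\Pi=(\Pi_1,\dots,\Pi_q)$ of cells, and its \emph{support} in $Y^q$ is the product of their images. It is a \emph{point box} if all its cells are points. If $\Pi_i$ is a tail, let $\Pi^{i,0}$ and $\Pi^{i,+}$ be the boxes obtained by replacing $\Pi_i$ by its head and by its rest. Two distinct boxes are \emph{aligned} if in every coordinate their cells are equal or have disjoint images. Aligned boxes have disjoint supports.

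The group $H^q$ has finitely many orbits on boxes, with finitely generated stabilizers. It also has finitely many orbits on aligned pairs. Indeed, two tails are never disjoint, and $H$ is transitive on pairs of distinct points and on pairs consisting of a tail and a point outside it.

\begin{proposition}[Finitely many relations]\label{prop:boxes}
Let $G=\langle S\mid R\cup N\rangle$, with $S\supset S_0$ and $R$ finite. There is a finitely presented group $\Gamma$ containing a central extension $\widetilde G$ of $G$, generated by lifts of the letters of $S$. If $G$ is elementary amenable, so is $\Gamma$. The presentation of $\Gamma$ consists of the words of $R$, written in these lifts, and relators that do not depend on $R$.
\end{proposition}

\begin{proof}
\emph{The presentation.} Let $K$ have a generator $s_\Pi$ for each $s\in S_0$ and each box $\Pi$, and also for each $s\in S\setminus S_0$ and each point box $\Pi$. Write $w_\Pi$ for the word $w$ in the generators at $\Pi$. The relations are:
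\begin{enumerate}[label=(K\arabic*),itemsep=1pt]
\item $w_\Pi=1$ for $w\in R_0$ and every box, and for $w\in R$ and every point box;
\item generators at aligned boxes commute;
\item $s_\Pi=s_{\Pi^{i,0}}\,(\beta_is)_{\Pi^{i,+}}$ for $s\in S_0$, whenever $\Pi_i$ is a tail.
\end{enumerate}
They form finitely many $H^q$-orbits, so $\Gamma=K\rtimes H^q$ is finitely presented by Lemma~\ref{lem:orbits}. The point boxes form one orbit, so each word of $R$ contributes one relator. Since $\Pi^{i,0}$ and $\Pi^{i,+}$ are aligned, (K3) holds for every word of $F(S_0)$ in place of $s$.

\emph{Refinement.} Take finitely many boxes. For large $h$, each of their tails becomes $\theta_h(n)=(1,n+h)$ after finitely many heads are removed, and each of their point cells lies outside $\theta_h$. The removed heads also lie outside $\theta_h$, by injectivity. Call a box a \emph{grid box} if each of its cells is $\theta_h$ or a point outside $\theta_h$. Distinct grid boxes are aligned. By repeated use of (K3), a generator at one of the given boxes is a word in generators at finitely many grid boxes inside its support. In particular, generators at boxes with disjoint supports commute.

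\emph{The lamplighter relators are central.} Let $N'$ be the set of $w\in F(S_0)$ such that $w_\Pi$ is central in $K$ for every box $\Pi$. It is a normal subgroup containing $R_0$. Let $w\in N'$ and $u=\beta_iw$. We show that $u\in N'$.

If $\Pi_i$ is a tail, write $\Pi=\Xi^{i,+}$. Then $u_\Pi=w_{\Xi^{i,0}}^{-1}\,w_\Xi$ is central.

If $\Pi_i$ is a point $y$, write $\Pi=\Xi^{i,0}$. Then
\[
u_\Pi=u_\Xi\,(\beta_iu)_{\Xi^{i,+}}^{-1},
\]
and $u_\Xi$ is central by the first case. By (K3), the group $K$ is generated by generators at boxes whose $i$th cell either is $y$ or does not contain $y$. A box of the first kind has support disjoint from that of $\Xi^{i,+}$. A box of the second kind has support disjoint from that of $\Pi$. In both cases its generators commute with $u_\Pi$. So $u_\Pi$ is central.

Lemma~\ref{lem:baumslag} now gives $N\subset N'$.

\emph{Amenability.} Modulo the centre $Z(K)$, the generators at a point box generate a quotient of $G$, and those at any other box generate a quotient of $W$. By refinement, every finitely generated subgroup of $K/Z(K)$ lies in a quotient of a finite direct product of copies of $G$ and $W$. If $G$ is elementary amenable, then so are $K/Z(K)$, $K$ and $\Gamma$.

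\emph{The group $G$ survives.} We map $K$ to the group of all functions $Y^q\to G$. The points in the support of a box $\Pi$ are indexed by the $n\in\N^q$ that vanish in the coordinates where $\Pi$ has a point cell. For $s\in S_0$, send $s_\Pi$ to the function whose value at the point with index $n$ is the image in $G$ of $\beta_1^{n_1}\cdots\beta_q^{n_q}(s)\in W$, and which is trivial off the support. For $s\in S\setminus S_0$, use the value $s$ at the single point of $\Pi$. Relations (K1) and (K2) clearly hold, and (K3) holds because the $\beta_i$ commute on $W$.

Fix a point box $o$ and let $\widetilde G=\langle s_o:s\in S\rangle$. Evaluation at $o$ maps $\widetilde G$ onto $G$ by $s_o\mapsto s$. A word $w$ that is trivial in $G$ is a product of conjugates of words of $R^{\pm1}$ and $N$, so $w_o$ is central. Hence $\widetilde G$ is a central extension of $G$.
\end{proof}

\section{Proof of Theorem B}

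The four steps give a single finite presentation with one variable relator. Part~(a) below holds for every $e$, whether or not $\A_e$ is locally finite, and the proof of Theorem~A depends on this.

\begin{theorem}[Uniform embedding]\label{thm:uniform}
There are a finite presentation $\langle\Sigma\mid\mathcal R\rangle$ and a computable sequence of words $w_e$ such that the groups $\Gamma_e=\langle\Sigma\mid\mathcal R,w_e\rangle$ have the following properties.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item For every $e$ there is a homomorphism $\eta:\St(\A_e)\to\Gamma_e$ with kernel contained in $K_2(\A_e)$. A word for $\eta(x_{ij}(X_k))$ can be computed from $i,j,k$.
\item If $\A_e$ is locally finite, then $\Gamma_e$ is elementary amenable.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma_e$ be the group obtained from Propositions~\ref{prop:algebra}, \ref{prop:relative} and~\ref{prop:boxes}. Its presentation has the stated form, and (b) holds.

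The preimage of $\St(\B)$ in $\widetilde G$ is a central extension of $\St(\B)$, so it splits. Let $\eta$ be the map $\St(\A_e)\to\St(\B)$, $x_{ij}(a)\mapsto x_{ij}(\iota(a))$, followed by a splitting. An element whose matrix is $I+V\in E(\A_e)$ is sent to an element of $\St(\B)$ whose matrix is $I+\iota(V)$. Since $\iota$ is injective, the kernel of $\eta$ lies in $K_2(\A_e)$.

As $\iota(X_k)$ is a known monomial, Lemma~\ref{lem:steinberg} writes $x_{ij}(\iota(X_k))$ as the commutator of two known words that represent elements of $\St(\B)$. A splitting of a central extension sends a commutator to the commutator of arbitrary lifts. So the same expression in the letters $s_o$ represents $\eta(x_{ij}(X_k))$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\G$ be recursively presented and locally finite, and let $\A$ be the direct limit of the matrix algebras $M_{n!}(\F_2[\G])$ along the unital diagonal embeddings. Then $\A$ is recursively presented and locally finite.

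The functors $K_1$ and $K_2$ are Morita invariant and commute with direct limits, and an $n$-fold diagonal embedding induces multiplication by $n$~\cite[Chapter~III]{Weibel}. Hence $K_i(\A)=K_i(\F_2[\G])\otimes\mathbb Q$ for $i=1,2$. The groups $K_1(\F_2[\G])=H_1(\GL(\F_2[\G]))$ and $K_2(\F_2[\G])=H_2(E(\F_2[\G]))$ are torsion, being homology groups of locally finite groups. So $K_1(\A)=K_2(\A)=0$, and $\St(\A)=E(\A)=\GL(\A)$. This group contains $\G$, and Theorem~\ref{thm:uniform} embeds it in a finitely presented elementary amenable group.
\end{proof}

\part{The group and the channel (Theorems A and C)}

\section{A self-referential presentation, and the proof of Theorem A}\label{sec:group}

We now place a sequence of solution groups in one group $\Gamma_e$. The $n$th linear system comes from a machine that knows the presentation of $\Gamma_e$. The machine computes how accurate a model must be to satisfy the next system, evaluates $f$ at that accuracy, and halts only if its own game has no good strategy of that size.

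First we lift solution groups from the units of an algebra to its Steinberg group. For an element $u$ of an algebra $\A$ with $u^2=1$, put
\[
w_{ij}(u)=x_{ij}(u)x_{ji}(u)x_{ij}(u),\qquad h_{ij}(u)=w_{ij}(u)w_{ij}(1),\qquad\tilde u=h_{12}(u)h_{34}(u).
\]
The matrix of $\tilde u$ is $\operatorname{diag}(u,u,u,u,1,\dots)$.

\begin{lemma}[Lifting solutions]\label{lem:lift}
If $s\mapsto u_s$ is a homomorphism $\mathcal S(L)\to\A^\times$, then $s\mapsto\tilde u_s$, on the generators, defines a homomorphism $\mathcal S(L)\to\St(\A)$.
\end{lemma}

\begin{proof}
The images of the letters of any one relator generate an elementary abelian $2$-group $V$. So it suffices to show that $u\mapsto\tilde u$ is a homomorphism on $V$, and we may compute over the commutative ring $\F_2[V]$. There $h_{ij}(u)h_{ij}(v)h_{ij}(uv)^{-1}$ is the Steinberg symbol $\{u,v\}$, which is central, independent of $i$ and $j$, and bimultiplicative~\cite[\S9]{Milnor}. The elements $h_{12}(\cdot)$ and $h_{34}(\cdot)$ commute, so $\tilde u\tilde v=\{u,v\}^2\,\widetilde{uv}$. Finally $\{u,v\}^2=\{u^2,v\}=1$.
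\end{proof}

\begin{theorem}[Weighted form of Theorem A]\label{thm:weighted}
Let $F:\N\to\N$ be computable and nondecreasing. There are an index $e$ and a word $z$ such that $\Gamma_e$ is elementary amenable, $z\ne1$ in $\Gamma_e$, and the following holds. For every $\Delta>0$ and all sufficiently large integers $r$, a weighted model of $\langle\Sigma\mid\mathcal R,w_e\rangle$ of defect $1/r$, in which $z$ has displacement at least $\Delta$, has dimension greater than $F(r)$.
\end{theorem}

\begin{proof}
Let $(M_k)$ be a standard enumeration of Turing machines, and write $L_{k,n}$ for the system $L_{M_k,n}$ of Theorem~\ref{thm:lin}. Steps 1 and 2 apply to every $k$.

\emph{Step 1: a group for each machine.} Let $\G^{(k)}$ be generated by one letter $J$ and the variables of all the systems $L_{k,n}$, $n\ge1$, taken to be disjoint. Impose the relations of every $\mathcal S(L_{k,n})$, and make variables of different systems commute. In addition, for each $n$ search in a fixed order for a homomorphism from $\mathcal S(L_{k,n})$ to a finite group that does not kill $J$. If the search succeeds, impose all words in the kernel of the first homomorphism found.

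These relations are recursively enumerable, uniformly in $k$. So $\F_2[\G^{(k)}]=\A_{e(k)}$ with $e(k)$ computable. Lemma~\ref{lem:lift} and Theorem~\ref{thm:uniform}(a) give homomorphisms
\[
\mathcal S(L_{k,n})\longrightarrow\Gamma_{e(k)},\qquad s\longmapsto\eta(\tilde s)\quad\text{on generators},
\]
with computable words for the images of the generators. The word $z$ for the image of $J$ does not depend on $n$.

\emph{Step 2: the accuracy that each system needs.} Substitute these words into a relator of $\mathcal S(L_{k,n})$. The result is trivial in $\Gamma_{e(k)}$, so an exhaustive search writes it as a product of conjugates of defining relators and their inverses. This search ends whether or not $M_k$ halts. By~\eqref{eq:derivation} we obtain a total computable function $C(k,n)\ge1$, which we also take to exceed the lengths of the words, with the following property. A weighted model of $\Gamma_{e(k)}$ of defect $\delta$ gives a weighted model of $\mathcal S(L_{k,n})$ of defect $C(k,n)\delta$, with the same $\xi$ and with $J$ sent to $\phi(z)$. With $c_0$ from Lemma~\ref{lem:strategy}, put
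\[
r(k,n)=\sum_{j=1}^n\bigl\lceil jC(k,j)/c_0\bigr\rceil .
\]
This is total computable and strictly increasing in $n$, and $C(k,n)/r(k,n)\le c_0/n$.

\emph{Step 3: the machine.} Consider the statement
\begin{equation}\label{eq:small}
\begin{gathered}
\text{the game of $L_{k,n}$ can be won with probability at least $0.99$}\\
\text{on $\mathbb C^D\otimes\mathbb C^D$ for some $D\le F(r(k,n+1))$.}
\end{gathered}
\end{equation}
It is a sentence of the first-order theory of the reals, computable from $k$ and $n$, so its truth is decidable~\cite{Tarski}. By Kleene's recursion theorem~\cite[Chapter~11]{Rogers} there is a $k$ such that, for every $n\ge1$, the machine $M_k$ halts on $n$ if and only if~\eqref{eq:small} is false. Fix this $k$ and put $e=e(k)$.

If $M_k$ did not halt on some $n\ge1$, then~\eqref{eq:small} would hold, while Theorem~\ref{thm:lin} would give $\omega^*(L_{k,n})\le0.9135$. This is a contradiction. So $M_k$ halts on every $n\ge1$, and~\eqref{eq:small} is always false.

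\emph{Step 4: amenability.} By Theorem~\ref{thm:lin}, each $\mathcal S(L_{k,n})$ has a finite-dimensional representation with $J\mapsto-I$. Finitely generated linear groups are residually finite~\cite{Malcev}, so every search in Step~1 succeeds. Let $\G_n$ be the finite image it finds. Then $\G^{(k)}$ is the direct sum of the $\G_n$ with their central involutions $J$ identified. It is locally finite, and $J\ne1$ in it. Hence $\A_e$ is locally finite and $\Gamma_e$ is elementary amenable. The matrix of $\tilde J$ is not the identity, so $\tilde J\notin K_2(\A_e)$ and $z\ne1$.

\emph{Step 5: the bound.} Given $r\ge r(k,1)$, choose $n$ with $r(k,n)\le r<r(k,n+1)$. For large $r$ we have $1/n\le\Delta$. A model as in the statement, of dimension $D$, then gives a model of $\mathcal S(L_{k,n})$ of defect $C(k,n)/r\le c_0/n\le c_0\Delta$, in which $J$ has displacement at least $\Delta$. Lemma~\ref{lem:strategy} gives a strategy on $\mathbb C^D\otimes\mathbb C^D$ that wins with probability at least $0.99$. Since~\eqref{eq:small} is false, $D>F(r(k,n+1))\ge F(r)$.
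\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $f$ is nondecreasing. Apply Theorem~\ref{thm:weighted} with $F(r)=f(r^3)$, and let $\Gamma=\Gamma_e$. Taking $\xi=I/\sqrt D$ gives~(b).

(a) Let $l$ bound the lengths of $z$ and of the relators. Let $E$ consist of $1$, the generators, their inverses, and the elements represented by the prefixes of $z$ and of the relators. Its profile is finite because $\Gamma$ is amenable.

Let $\pi:E\to\Sym(D)$ be a model at accuracy $1/r$, and put $\phi(s)=\pi(s)$ for each generator $s$. Inverting a letter and appending a letter each cost at most $1/r$, so $d_H(\phi(w),\pi(w))\le2l/r$ when $w$ is $z$ or a relator. A permutation matrix $P$ has $\|P-I\|_2^2=2d_H(P,\mathrm{id})$. Hence, with $\xi=I/\sqrt D$, the defect is at most $2\sqrt{l/r}$, which is at most $1/\lceil r^{1/3}\rceil$ for large $r$. Since $z\ne1$, the permutation $\phi(z)$ moves a fraction at least $1-(2l+1)/r$ of the points, so $z$ has displacement at least $1$ for large $r$. Therefore $D>F(\lceil r^{1/3}\rceil)\ge f(r)$.

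(c) Let $V\subset\Gamma$ be finite and nonempty, with $|sV\setminus V|\le|V|/r$ for every generator $s$. Extend left multiplication by $s$, where it stays in $V$, to a permutation $\phi(s)$ of $V$. For a word $w$ of length at most $l$, the permutation $\phi(w)$ agrees with multiplication by $w$ on all but $l|V|/r$ points. The estimates in~(a) apply and give $|V|\ge f(r)$.
\end{proof}

\section{The channel, and the proof of Theorem C}\label{sec:channel}

Douglas and Mghirbi show that one round of a device leaves a weighted model on its memory. Theorem~\ref{thm:weighted} bounds the dimension of exactly such models, so it can take the place of their entropy count.

\paragraph{Services.} We use the definitions of~\cite[Section~9]{DM}. A \emph{round} on $M_d$ is a channel $\Psi(X)=\Tr_D\,U(X\otimes\rho)U^*$, given by a unitary $U$ on $\mathbb C^d\otimes\mathbb C^D$ and a state $\rho$ of the bath $\mathbb C^D$. It is a \emph{finite tracial factorization} if $\rho=I/D$. The diamond distance is half the diamond norm of the difference.

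A \emph{service} of $n$ uses of $\Phi$ is a device with $Q$ qubits of \emph{memory}. For each use it applies a unitary, fixed in advance, to the input and the memory, and releases the output. Between uses it may trade memory qubits for fresh qubits in a fixed state. Its \emph{exchange} is the number of qubits traded. Its \emph{purity} is the number of initial and imported qubits minus their entropy. Its \emph{error} is the largest half trace distance by which an adaptive observer can separate it from $n$ independent uses of $\Phi$. It is at the \emph{rank rate} if its exchange is at most $\frac n2\log r_*$, where $r_*$ is the Choi rank of $\Phi$.

Let $\mathcal J$ denote the normalized Choi state, $P_\Phi$ the support projection of $\mathcal J(\Phi)$, and $\mathrm S$ the von Neumann entropy. The sum of the leakage and the entropy production of a round is
\[
\nu=\Tr\bigl[(I-P_\Phi)\mathcal J(\Psi)\bigr]+\mathrm S\bigl(\Tr_d\,U(I/d\otimes\rho)U^*\bigr)-\mathrm S(\rho).
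\]

\paragraph{Four results on gadget channels.} To a finite set of relators of a finitely generated group, each of length at least two, \cite[Section~9]{DM} attaches a \emph{gadget channel} $\Phi$. We use the following results about it, for services of error at most $1/16$.
\begin{enumerate}[label=(G\arabic*),itemsep=1pt]
\item If a service of $n\ge2$ uses has memory $Q$ and purity at most $B$, where $B\ge\log n$, then there is a round with $D=2^Q$ and $\nu\le4B/n$ within diamond distance $1/15$ of $\Phi$~\cite[Theorem~9.1]{DM}.
\item Suppose that $j^{-1}ab$ is a relator, for generators $a,b,j$ with $j\ne1$ in the group. There is a constant $C_\Phi$ such that every round within diamond distance $1/8$ of $\Phi$ gives a weighted model of dimension $D$ and defect $\delta=C_\Phi\sqrt\nu$, in which $ab$ has displacement at least $1-\delta$~\cite[Lemma~C.1]{DM}.
\item A service at the rank rate has purity less than $3Q+6$~\cite[Proposition~13.1]{DM}.
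\item If the group is sofic, then $\Phi$ is a limit of finite tracial factorizations and has services of zero purity for every $n$~\cite[Proposition~12.1]{DM}. For every $\epsilon>0$ it also has services at the rank rate with $Q\le\epsilon n+O_\epsilon(\log n)$. This is~\cite[Theorem~12.2]{DM}, applied to the good points of one sufficiently accurate sofic model as in the proof of~\cite[Corollary~12.3]{DM}.
\end{enumerate}

\begin{proof}[Proof of Theorem C]
Decreasing $g$ and increasing $f$ only strengthens the claims. So we may assume that $g(n)\le\sqrt n$, that $f$ is nondecreasing, and that
\begin{equation}\label{eq:fg}
f(\lfloor g(n)/4\rfloor)\ge n\qquad(n\in\N).
\end{equation}
The last condition can be met by a computable $f$ because $g$ is computable, nondecreasing and unbounded.

\emph{The channel.} Take the presentation of Theorem~\ref{thm:weighted} for $F(r)=2^{f(r^9)}$. Let $a$ be one of its generators, and add letters $j,b$ with the relators $j^{-1}z$ and $j^{-1}ab$. This does not change the group. Pad any relator of length less than two with $aa^{-1}$, and let $\Phi$ be the gadget channel. The group is amenable, so (G4) gives the closure property and the services in the last sentence of the theorem.

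\emph{One round.} Consider a round within diamond distance $1/8$ of $\Phi$, with $\nu\le4/r$. By (G2) it gives a weighted model of defect $\delta=2C_\Phi/\sqrt r$. By the two new relators, $\phi(z)\xi$ is within $2\delta$ of $\phi(ab)\xi$, so $z$ has displacement at least $1-3\delta$. For large $r$ this is at least $1/2$, and $\delta\le1/\lceil r^{1/3}\rceil$. Theorem~\ref{thm:weighted} gives
\begin{equation}\label{eq:round}
\log D\ \ge\ f(r^3).
\end{equation}

(a) A finite tracial factorization produces no entropy, and its leakage is at most its diamond distance from $\Phi$. So $\nu\le1/r$, and~\eqref{eq:round} applies.

(b) By (G1) and~\eqref{eq:round}, $Q\ge f(r^3)\ge f(r)$. For the second claim take $B=\sqrt n$ and $r=\lfloor\sqrt n\rfloor$; then $r^3\ge n$ for large $n$.

(c) Suppose that $Q<n/g(n)$. By (G3), for large $n$ the purity is at most $B=4n/g(n)$. With $r=\lfloor g(n)/4\rfloor$ we have $\log n\le B\le n/r$, and $r$ is large when $n$ is. Part~(b) and~\eqref{eq:fg} give $Q\ge n$, a contradiction.
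\end{proof}

\section{Open problems}

\begin{enumerate}[label=(\arabic*)]
\item \emph{Solvable groups.} Our groups contain every finite group. How large can the profile of a chunk of a finitely presented solvable group be?
\item \emph{Prescribed growth.} Theorem~A gives no matching upper bound. Which computable functions are sofic profiles, up to rescaling the argument?
\item \emph{Other amenable groups.} The proof of Theorem~B needs $E(\B)$ to be amenable, and this is where local finiteness enters. Does every recursively presented elementary amenable group embed in a finitely presented one?
\end{enumerate}

\end{document}
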